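\documentclass{amsart}

\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\newcommand{\ghto}{\overset{GH}\longrightarrow}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Sing}{\mathcal{S}}

\title[Intermediate Ricci curvature and fundamental groups]{Intermediate Ricci curvature and \\ stability of fundamental groups}
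\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two closed $n$-manifolds with
$$\Ric_{n-2}\ge-(n-2),\quad \diam\le D,\quad \vol\ge v>0$$
have isomorphic fundamental groups if they are sufficiently Gromov-Hausdorff close. Pan asked whether this holds for $\Ric=\Ric_{n-1}$, and Brena showed that it does not. Thus for $n\ge4$, Ricci curvature is the only intermediate Ricci curvature for which $\pi_1$-stability fails. For a convergent sequence, we identify the fundamental group with that of the limit space minus its effective codimension $3$ stratum. Both results come from a Lefschetz-type theorem for every $k$: under a lower bound on $\Ric_k$, complexes of dimension $n-k$ can be moved off the effective $(k-1)$-th singular stratum.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M_i\ghto X$ be a noncollapsing sequence of closed $n$-manifolds. How much of the topology of $M_i$ can be read from $X$ depends on which curvature is bounded from below. Between sectional and Ricci curvature lie the intermediate Ricci curvatures: for $1\le k\le n-1$, one writes $\Ric_k\ge -k\kappa$ if
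$$\sec(e_0,e_1)+\dots+\sec(e_0,e_k)\ge -k\kappa$$
for all orthonormal vectors $e_0,\dots,e_k$. We consider closed $n$-manifolds with
\begin{equation}\label{eq:cond}
\Ric_k\ge -k,\quad \diam\le D,\quad \vol\ge v>0.
\end{equation}
This condition becomes weaker as $k$ increases. When $k=1$, it bounds the sectional curvature, and Perelman's stability theorem \cite{Per} determines the homeomorphism type of $M_i$ from $X$; see also \cite{GPW}. When $k=n-1$, it bounds the Ricci curvature. In this case $\pi_1(M_i)$ can differ from $\pi_1(X)$ \cite{Ot}, but it is trapped between two groups attached to $X$.

\begin{thm}\cite{PW,Pan}\label{thm:known}
Let $M_i\ghto X$ satisfy (\ref{eq:cond}) with $k=n-1$. If $\epsilon$, and then $\delta$, are small, then for all large $i$ there are surjective homomorphisms
$$\pi_1(\Reg^\circ_{\epsilon,\delta})\longrightarrow \pi_1(M_i)\longrightarrow \pi_1(X),$$
where $\Reg^\circ_{\epsilon,\delta}$ is the interior of the $(\epsilon,\delta)$-regular set of $X$.
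\end{thm}

Pan constructed the first homomorphism as a step towards the following problem, which he posed for $k=n-1$ as a strengthening of Anderson's finiteness theorem \cite{An}.

\begin{quest}\label{quest:stab}
Do two closed $n$-manifolds with (\ref{eq:cond}) have isomorphic fundamental groups once they are sufficiently Gromov-Hausdorff close? Equivalently, does $X$ determine $\pi_1(M_i)$?
\end{quest}

Brena \cite{Br} found a counterexample for Ricci curvature in dimension $4$. Bellati and Bustamante \cite{BB} then gave Ricci-flat counterexamples in all dimensions $n\ge4$. Our main result says that the answer is affirmative for every other value of $k$.

\begin{mainthm}\label{thm:stab}
Given $n\ge3$ and $D,v>0$, there is $\epsilon(n,D,v)>0$ such that the following holds. If $M$ and $N$ are closed $n$-manifolds with
$$\Ric_{n-2}\ge-(n-2),\quad \diam\le D,\quad \vol\ge v$$
and $d_{GH}(M,N)\le\epsilon(n,D,v)$, then $\pi_1(M)$ and $\pi_1(N)$ are isomorphic.
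\end{mainthm}

Stability theorems are usually derived from uniform local contractibility. That route is not available here: under the hypotheses of Theorem \ref{thm:stab}, non-contractible loops can be arbitrarily short, and $\pi_1(M_i)$ can still differ from $\pi_1(X)$ (Example \ref{exmp:otsu}). We instead find $\pi_1(M_i)$ on an open subset of $X$, defined by the quantitative stratification of Cheeger-Naber \cite{CN1}. A ball $B_r(x)$ is \emph{$(l,\eta)$-symmetric} if its pointed Gromov-Hausdorff distance to the $r$-ball around the vertex of some metric cone $\R^l\times C(L)$ is less than $\eta r$. We set
\begin{align*}
\Reg^l_\eta&=\{x\in X\ |\ B_r(x)\text{ is $(l,\eta)$-symmetric for some }0<r<\eta\},\\
\Sing^{l-1}_\eta&=X-\Reg^l_\eta.
\end{align*}
The set $\Reg^l_\eta$ is open, contains all regular points, and depends only on the metric space $X$.

\begin{mainthm}\label{thm:formula}
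Given $n\ge3$ and $D,v>0$, there is $\eta_0(n,D,v)>0$ with the following property. Let $M_i\ghto X$ be a sequence of closed $n$-manifolds satisfying (\ref{eq:cond}) with $k=n-2$, and let $0<\eta\le\eta_0$. Then for all large $i$,
$$\pi_1(M_i)\simeq\pi_1(X-\Sing^{n-3}_\eta).$$
\end{mainthm}

In other words, one keeps the singularities of codimension $2$ and removes the deeper ones. The reason is that discs in $M_i$, and not only loops, can be moved away from $\Sing^{n-3}_\eta$. This is a case of the next theorem, which holds for all $k$.

\begin{mainthm}\label{thm:lefschetz}
Let $1\le k\le n-1$ and let $M_i\ghto X$ be a sequence of closed $n$-manifolds with (\ref{eq:cond}). Given $\eta,\rho>0$, there is $\delta>0$ such that the following holds for all large $i$.

Every map from a finite simplicial complex of dimension at most $n-k$ to $M_i$ is homotopic to a map whose image has distance at least $\delta$ from $\Sing^{k-1}_\eta$. The homotopy moves each point by less than $\rho$, and it is stationary at the points whose image has distance at least $\rho$ from $\Sing^{k-1}_\eta$.
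\end{mainthm}

For $k=n-1$ and small $\eta$, the points of $\Reg^{n-1}_\eta$ are almost regular. Theorem \ref{thm:lefschetz} then moves all loops into an effective regular set, which is the surjectivity theorem of \cite{Pan}. Each time $k$ drops by one, we gain one dimension.

\begin{rems}
(1) Morse theory under $k$-convexity goes back to Sha \cite{Sha} and Wu \cite{Wu}, and was applied to open manifolds with $\Ric_k>0$ by Shen \cite{Shen}. Recently, Reiser and Zarei \cite{RZ} studied the local topology of manifolds with lower bounds on $\Ric_k$. Answering one of their questions, Chen and Ma \cite{CM} proved that an open manifold with $\Ric_2\ge0$ and Euclidean volume growth is diffeomorphic to $\R^n$.\\
(2) Theorem \ref{thm:lefschetz} suggests that $X$ may determine $\pi_j(M_i)$ for all $j\le n-k-1$. We prove this only for $j=1$.
\end{rems}

The main step of the proofs is to construct strictly $k$-convex functions on manifolds close to a cone $\R^m\times C(L)$ with $m\le k-1$. Averaging distance functions, as one does for sectional curvature, gives only $(k+1)$-convexity, and this loss of one dimension would be fatal for Theorem \ref{thm:stab}. We therefore argue by duality, in the manner of Harvey-Lawson \cite{HL1,HL2}. If the desired function does not exist, then there is a compact set that obeys the maximum principle of a $k$-dimensional minimal submanifold; such sets were studied by White \cite{Wh}. Its distance function satisfies a Laplacian comparison of Heintze-Karcher type (compare \cite{Cha} and \cite[Proposition 2.3]{CM}), which we show to be incompatible with the Cheeger-Colding approximation of the cone. Morse theory, as in the proof of the Lefschetz theorem by Andreotti-Frankel \cite{AF}, and an induction on the volume density then give Theorem \ref{thm:lefschetz}. A bordism argument handles the singularities of codimension $2$.

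\tableofcontents

\section{Preliminaries}\label{sec:pre}

We realize every convergent sequence inside one metric space, where it converges in the Hausdorff sense on bounded sets. This gives a meaning to distances between points of different spaces and to uniform convergence of functions and maps. We write $B_r(A)$ for the open $r$-neighborhood of a set $A$; a ball centered at a point of a manifold is taken inside that manifold.

\subsection{Noncollapsing Ricci limit spaces}

By averaging, $\Ric_k\ge-k\kappa$ implies $\Ric\ge-(n-1)\kappa$. Hence the results below apply to all the sequences in this paper.

\begin{thm}\cite{Co,CC2,CC3}\label{pre:CC}
Consider complete pointed $n$-manifolds $(M,p)$ with $\Ric\ge-(n-1)$ and $\vol(B_1(p))\ge\nu>0$, together with their limits.\\
(1) The Hausdorff measure $\mathcal{H}^n$ of balls is continuous under pointed convergence and satisfies the Bishop-Gromov inequality.\\
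(2) The singular set of a limit has Hausdorff dimension at most $n-2$. The complement of any closed set of singular points is path connected.\\
(3) There is $\epsilon(n)>0$ such that if $r\le\epsilon(n)$ and $B_r(z)\subseteq M$ is $\epsilon(n)r$-close to a Euclidean $n$-ball of radius $r$, then $B_t(z)$ is contractible in $B_{2t}(z)$ for all $t\le r/10$.
\end{thm}

Let $v_{-1}(r)$ be the volume of an $r$-ball in hyperbolic $n$-space. On a limit space $X$, the ratio
$$\vartheta(x,r)=\mathcal{H}^n(B_r(x))/v_{-1}(r)$$
is continuous in $x$ and increases, as $r\downarrow0$, to the \emph{density} $\theta(x)\in(0,1]$. In particular, $\theta$ is lower semicontinuous.

Blow-up arguments lead to sequences of complete $n$-manifolds with
\begin{equation}\label{eq:blowup}
(M_i,p_i)\ghto(Y,o),\quad \Ric_k\ge-k\kappa_i,\quad\kappa_i\to0,\quad \vol(B_1(p_i))\ge\nu>0.
\end{equation}
If $Y=\R^m\times C(L)$ and $o$ is its standard vertex, we call $\R^m\times\{\text{vertex}\}$ the \emph{axis}. We denote by $y:Y\to\R^m$ the projection and by $s$ the distance to the axis, so that $d(o,\cdot)^2=|y|^2+s^2$.

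\begin{thm}\cite{CC1,CC2,CN1,CN2}\label{pre:cone}
Assume (\ref{eq:blowup}).\\
(1) If $z\in Y$ and $t^{-n}\mathcal{H}^n(B_t(z))$ is independent of $t$, then $Y$ is a metric cone with vertex $z$.\\
(2) If $Y=\R^m\times C(L)$ with $m$ maximal, then all vertices of $Y$ lie on the axis.\\
(3) If $Y=\R^{n-2}\times C(L)$, then $C(L)$ is the cone over a circle.\\
(4) If $Y=\R^m\times C(L)$ and $R>0$, then for large $i$ there are smooth maps $b_i:B_R(p_i)\to\R$ and $y_i:B_R(p_i)\to\R^m$ that converge uniformly to $d(o,\cdot)^2$ and $y$, with
$$\Delta b_i=2n,\quad \Delta y_i^j=0,\quad |\nabla y_i^j|\le1+o(1)\qquad(1\le j\le m).$$
\end{thm}

The functions in (4) are those from the proofs of the almost cone and almost splitting theorems \cite{CC1}. The sharp gradient bound is from \cite{CN2}.

\begin{thm}\cite{PW}\label{pre:PW}
Let $X$ be a noncollapsing Ricci limit space. For every $x\in X$ and $R>0$, there is $r>0$ such that all loops in $B_r(x)$ are contractible in $B_R(x)$.
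\end{thm}

\subsection{Nearby loops}

Two paths $\sigma,\sigma'$ are \emph{$\lambda$-close} if $d(\sigma(t),\sigma'(t))\le\lambda$ for all $t$. If two geodesic spaces have Hausdorff distance less than $h$, then every path in one is $5h$-close to a broken geodesic in the other, whose endpoints may be prescribed within distance $h$ of the original ones. Null-homotopies are transferred by the following standard lemma; see \cite{Tu,PW,Pan}.

\begin{lem}\label{lem:nearby}
Let $N$ be a geodesic subspace of a metric space, $N'\subseteq N$, and $\lambda>0$. Let $E\subseteq B_{\lambda/100}(N)$ be a set such that, for each $z\in E$, all loops in $N\cap B_\lambda(z)$ are contractible in $N'$. If a loop $\sigma$ is contractible in $E$, then every loop $\sigma'$ in $N$ that is $\lambda/10$-close to $\sigma$ is contractible in $N'$.
\end{lem}

\begin{proof}
Let $H:D^2\to E$ extend $\sigma$. Triangulate $D^2$ so that the image of each triangle has diameter less than $\lambda/100$. We define a map from the $1$-skeleton to $N$: use $\sigma'$ on $\partial D^2$, send each interior vertex to a point $\lambda/100$-close to its image under $H$, and send the remaining edges to minimal geodesics. The boundary of each triangle lands in some $B_\lambda(z)$ with $z\in E$, so it can be filled in $N'$.
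\end{proof}

\section{Illustrative examples}\label{sec:exmp}

The first example shows that the stratum $\Sing^{n-3}_\eta$ has to be removed in Theorem \ref{thm:formula}. The second shows what goes wrong for Ricci curvature. Neither is used in the proofs.

\begin{exmp}\label{exmp:otsu}
We check that a variant of Otsu's metrics \cite{Ot} has $\Ric_{n-2}\ge0$. For $0<\epsilon\le1$ and $r\in[0,\pi]$, let
$$f=\tfrac12\left(\sin r+\epsilon\arctan(\epsilon^{-1}\sin r)\right),\quad h=(\sin^2r+\epsilon^2)^{1/2}.$$
Then $g_\epsilon=dr^2+f^2ds_{17}^2+(h/5)^2ds_4^2$ is a smooth metric on $S^{18}\times\R P^4$. Its curvature operator is diagonal in an adapted orthonormal frame $\{e_a\}$. Label the radial direction by $0$ and the two factors by $1$ and $2$. The warped product formulas give the sectional curvatures
\begin{gather*}
\tfrac12+\epsilon^2h^{-4}\cos^2r\le K_{01}\le4h^{-2},\quad K_{02}=h^{-2}\sin^2r-\epsilon^2h^{-4}\cos^2r,\\
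K_{11}\ge\tfrac12h^{-2},\quad -h^{-2}\le K_{12}\le0,\quad K_{22}\ge24h^{-2}.
\end{gather*}
Hence the three eigenvalues of the Ricci tensor satisfy
\begin{gather*}
17K_{01}+4K_{02}\ge13K_{01},\quad K_{01}+16K_{11}+4K_{12}\ge K_{01}+8K_{11},\\
K_{02}+17K_{12}+3K_{22}\ge2K_{22}.
\end{gather*}
In each case $\Ric(e_a,e_a)\ge2\max_b\sec(e_a,e_b)>0$. For orthonormal vectors $u$ and $w$, it follows that
$$\sec(u,w)\le2\sum_{a\ne b}\max\{\sec(e_a,e_b),0\}\,u_a^2w_b^2\le\Ric(u,u),$$
which means $\Ric_{n-2}\ge0$. As $\epsilon\to0$, the metrics converge without collapsing to a suspension $X$ over $S^{17}\times\R P^4$. For small $\eta$, the set $\Sing^{n-3}_\eta$ consists of the two poles. Thus
$$\pi_1(X)=1,\quad \pi_1(S^{18}\times\R P^4)=\pi_1(X-\Sing^{n-3}_\eta)=\mathbb{Z}_2.$$
\end{exmp}

\begin{exmp}\label{exmp:anderson}
Anderson \cite{An} found metrics with $\Ric\ge0$ on $S^2\times S^2$ that converge to a suspension over $\R P^3$. A loop that generates $\pi_1(\R P^3)$ bounds a disc in $S^2\times S^2$, but the disc must pass near one of the poles. Hence for $n=4$ and $k=3$, the dimension $n-k$ in Theorem \ref{thm:lefschetz} cannot be raised, and the formula of Theorem \ref{thm:formula} fails.
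\end{exmp}

\section{Construction of $k$-convex functions}\label{sec:convex}

The goal of this section is Proposition \ref{prop:separate}, which separates subsets of an almost conical manifold by strictly $k$-convex functions.

\begin{defn}
A smooth function $f$ on a Riemannian manifold $M$ is \emph{strictly $k$-convex} at $z$ if the trace $\tr_S\nabla^2f$ is positive for every $k$-plane $S\subseteq T_zM$. A closed set $Z$ is \emph{$k$-minimal} at $z\in Z$ if no smooth function whose restriction to $Z$ has a local maximum at $z$ is strictly $k$-convex at $z$.
\end{defn}

Suppose that $Z$ is $k$-minimal at $z$ and that $\psi|_Z$ has a local maximum there. Testing with $e^{\Lambda\psi}$ gives $k$-planes $S_\Lambda\subseteq T_zM$ with $\tr_{S_\Lambda}(\nabla^2\psi+\Lambda\, d\psi\otimes d\psi)\le0$. Letting $\Lambda\to\infty$, we find a $k$-plane $S$ with
\begin{equation}\label{eq:plane}
d\psi|_S=0,\quad\tr_S\nabla^2\psi\le0.
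\end{equation}

The first lemma needs no curvature assumption.

\begin{lem}\label{lem:duality}
Let $K\subseteq\Omega$ be compact subsets of $M$, where $K$ may be empty, and let $x\in\Omega-K$. Suppose that there is no $f\in C^\infty(M)$ that is strictly $k$-convex on $\Omega$ and satisfies $f<f(x)$ on $K$. Then there is a nonempty compact set $Z\subseteq\Omega$ for which one of the following holds:\\
(1) $Z$ is $k$-minimal at all of its points;\\
(2) $x\in Z$, and $Z$ is $k$-minimal at all points of $Z-K$.
\end{lem}

\begin{proof}
Let $G$ be the compact space of tangent $k$-planes at points of $\Omega$. By assumption, the image of the linear map
$$C^\infty(M)\to C(G)\oplus C(K),\quad f\mapsto\left(\tr_S\nabla^2f,\ f(x)-f|_K\right)$$
misses the open convex cone of strictly positive functions. By the Hahn-Banach and Riesz theorems, there are nonnegative measures $V$ on $G$ and $\mu$ on $K$, not both zero, such that
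\begin{equation}\label{eq:measure}
\int_G\tr_S\nabla^2f\,dV=\int_K(f-f(x))\,d\mu\quad\text{for all }f\in C^\infty(M).
\end{equation}
Let $Z$ be the projection to $M$ of the support of $V$. If $\mu=0$, then $V\ne0$ and $Z$ is nonempty. If $\mu\neq0$, then testing (\ref{eq:measure}) with bump functions at $x$ shows that $x\in Z$. It remains to prove that $Z$ is $k$-minimal at every $z\in Z-\mathrm{supp}\,\mu$.

Suppose that $\psi$ is strictly $k$-convex at such a point $z$ and that $\psi|_Z$ has a local maximum there. Subtract $\psi(z)+d(z,\cdot)^4$ from $\psi$. Then there is a ball $B$ around $z$, with closure disjoint from $\mathrm{supp}\,\mu$, such that $\psi$ is strictly $k$-convex on $\overline B$ and negative on $(Z\cap\overline B)-\{z\}$. Take a cutoff function $\zeta\ge0$ supported in $B$ and equal to $1$ on a smaller ball $B'$ around $z$. Choose $t>0$ with $\psi<-t$ on $Z\cap(\overline B-B')$, and a smooth convex function $\chi$ with $\chi=0$ on $(-\infty,-t]$ and $\chi'>0$ on $(-t,\infty)$.

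The function $f=\zeta\cdot\chi(\psi)$ is nonnegative and vanishes on $\mathrm{supp}\,\mu$, so the right side of (\ref{eq:measure}) is nonpositive. On the other hand, $f$ vanishes near $Z-B'$, and on $B'$ we have $\nabla^2f\ge\chi'(\psi)\nabla^2\psi$. Thus the integrand on the left side is nonnegative over $Z$ and positive over a neighborhood of $z$. This is a contradiction.
\end{proof}

Next we show that $\Delta d_Z^2\le2(n-k)$ in the viscosity sense, up to a curvature error. This is the only place where a bound on $\Ric_k$, rather than on $\Ric$, is used. For $k=2$, the same combination of variation fields appears in \cite[Proposition 2.3]{CM}.

\begin{lem}\label{lem:comparison}
Let $M$ be complete with $\Ric_k\ge-k\kappa$, where $\kappa\ge0$. Let $Z\subseteq M$ be $k$-minimal at $z$, and let $\varphi$ be smooth near a point $w\in M$. If $(z,w)$ is a local minimum point of
$$Z\times M\ni(z',w')\mapsto d(z',w')^2-\varphi(w'),$$
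then
$$\Delta\varphi(w)\le2(n-k)+2(n-1)\kappa\,d(z,w)^2.$$
\end{lem}

\begin{proof}
Let $\gamma:[0,1]\to M$ be a minimal geodesic from $z$ to $w$, constant if $z=w$, and let $P_t$ be the parallel transport along $\gamma$. The first variation formula gives $\nabla\varphi(w)=2\dot\gamma(1)$. For $\xi\in T_zM$, write
$$K_t(\xi)=\langle R(P_t\xi,\dot\gamma)\dot\gamma,P_t\xi\rangle,\quad \mathcal{E}(\xi)=\int_0^1|\partial_t\exp_{\gamma(t)}(P_t\xi)|^2\,dt.$$
Define a smooth function near $z$ by
$$\psi(\exp_z\xi)=\varphi(\exp_wP_1\xi)-\mathcal{E}(\xi).$$
We have $\mathcal{E}(\xi)\ge d(\exp_z\xi,\exp_wP_1\xi)^2$, with equality at $\xi=0$. Hence $\psi|_Z$ has a local maximum at $z$. By the first and second variation formulas,
$$\nabla\psi(z)=2\dot\gamma(0),\quad\nabla^2\psi(\xi,\xi)=\nabla^2\varphi(P_1\xi,P_1\xi)+2\int_0^1K_t(\xi)\,dt.$$
Choose an orthonormal basis $e_1,\dots,e_n$ of $T_zM$ whose first $k$ vectors span the plane in (\ref{eq:plane}). These $k$ vectors are orthogonal to $\dot\gamma(0)$, and
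$$\sum_{j\le k}\nabla^2\varphi(P_1e_j,P_1e_j)\le-2\int_0^1\sum_{j\le k}K_t(e_j)\,dt.$$
For $j>k$, we keep $z$ fixed and use the variation field $tP_te_j$. This gives
$$\nabla^2\varphi(P_1e_j,P_1e_j)\le2-2\int_0^1t^2K_t(e_j)\,dt.$$
Adding these inequalities, we obtain
$$\Delta\varphi(w)\le2(n-k)-2\int_0^1\Big((1-t^2)\sum_{j\le k}K_t(e_j)+t^2\Ric(\dot\gamma,\dot\gamma)\Big)dt.$$
The integrand is at least $-(n-1)\kappa\,d(z,w)^2$.
\end{proof}

On a cone $Y=\R^m\times C(L)$, we consider the saddle functions
$$F_q=s^2-\beta|y-q|^2,\quad\text{where }q\in\R^m,\quad\beta=\frac1{4n^2-1}.$$

\begin{prop}\label{prop:separate}
Assume (\ref{eq:blowup}), where $Y=\R^m\times C(L)$ and $m\le k-1$. Let $R>0$ and let $K_i,K_i'\subseteq\overline{B}_R(p_i)$ be compact sets, with $K_i'$ nonempty, whose accumulation points lie in compact sets $K,K'\subseteq Y$, respectively. Suppose that for every $x\in K'$ there is $q\in\R^m$ such that $F_q<F_q(x)$ on $K$.

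Then for all large $i$, there is a smooth function that is strictly $k$-convex on $\overline B_R(p_i)$, negative on $K_i$, and positive on $K_i'$.
\end{prop}

\begin{proof}
Write $\Omega_i=\overline B_R(p_i)$. We claim that for large $i$ and every $x\in K_i'$, some strictly $k$-convex function $f$ on $\Omega_i$ satisfies $f<f(x)$ on $K_i$.

The claim implies the proposition. Indeed, after adding a constant, $f$ is negative on $K_i$ and positive near $x$. Take finitely many such functions $f_1,\dots,f_N$ whose positive sets cover $K_i'$. Then $\sum_je^{\Lambda f_j}-1$ has the required properties when $\Lambda$ is large.

Suppose that the claim fails at points $x_i\in K_i'$ along a subsequence. We may assume $x_i\to x\in K'$. Let $q$ be given by the hypothesis. After moving the base points along the axis, while keeping the sets $\Omega_i$, we may assume $q=0$. Since $x\notin K$, we have $x_i\notin K_i$ for large $i$. Lemma \ref{lem:duality} then provides sets $Z_i\subseteq\Omega_i$. Passing to a subsequence, the same alternative of that lemma holds for all $i$, and $Z_i$ converges to a compact set $Z\subseteq Y$.

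Consider the function
$$\varphi=\Big(1-\frac1{2n}\Big)d(o,\cdot)^2-|y|^2=\Big(1-\frac1{2n}\Big)s^2-\frac1{2n}|y|^2$$
on $Y$. For $z,w\in Y$, we have
$$d(z,w)^2\ge(s(z)-s(w))^2+|y(z)-y(w)|^2,$$
with equality when their components in $C(L)$ lie on a common ray from the vertex. Minimizing over $s(w)$ and $y(w)$ separately yields
\begin{equation}\label{eq:infconv}
\min_{w\in Y}\left(d(z,w)^2-\varphi(w)\right)=-(2n-1)s(z)^2+\frac{|y(z)|^2}{2n+1}=-(2n-1)F_0(z).
\end{equation}
The quantity being minimized tends to infinity with $d(o,w)$, uniformly for $z\in Z$. Thus there is $R'$ such that, for all $z\in Z$, every minimizer $w$ lies in $B_{R'-1}(o)$.

Apply Theorem \ref{pre:cone}(4) on $B_{2R'}(p_i)$ and set $\varphi_i=(1-\frac1{2n})b_i-|y_i|^2$. Then $\varphi_i\to\varphi$ uniformly. Since $m\le k-1$,
\begin{equation}\label{eq:lower}
\Delta\varphi_i=2n-1-2\sum_{j=1}^m|\nabla y_i^j|^2\ge2(n-k)+1-o(1).
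\end{equation}
Let $(z_i,w_i)$ minimize $d(z,w)^2-\varphi_i(w)$ over $Z_i\times\overline B_{R'}(p_i)$. A subsequence converges to a minimizer $(z,w)$ of the limit function over $Z\times\overline B_{R'}(o)$. By the choice of $R'$ and (\ref{eq:infconv}), the point $w$ lies in $B_{R'-1}(o)$, and $z$ maximizes $F_0$ on $Z$.

For large $i$, the set $Z_i$ is $k$-minimal at $z_i$. This is immediate in alternative (1). In alternative (2), we have $x\in Z$, so $F_0(z)\ge F_0(x)$; hence $z\notin K$ and $z_i\notin K_i$. Now Lemma \ref{lem:comparison} gives $\Delta\varphi_i(w_i)\le2(n-k)+o(1)$, which contradicts (\ref{eq:lower}).
\end{proof}

\section{Avoiding the singular strata}\label{sec:avoid}

In this section we prove Theorem \ref{thm:lefschetz}. We first move a disc off the axis of a cone. Since the axis is noncompact in general, we use two $k$-convex functions: $g$ pushes the disc off a compact piece of the axis, and $f$ keeps it away from the rest.

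\begin{lem}\label{lem:morse}
Let $f$ and $g$ be strictly $k$-convex functions on a Riemannian $n$-manifold $N$, not necessarily complete. Suppose that $\{g\le c\}$ is compact for some $c>0$. Let $j\le n-k$, and let $\sigma:D^j\to\{f>0\}$ be a map with $g>0$ on $\sigma(\partial D^j)$. Then $\sigma$ is homotopic in $\{f>0\}$, relative to $\partial D^j$, to a map into $\{g\ge0\}$.
\end{lem}

\begin{proof}
After subtracting small positive constants from $f$ and $g$, we may assume that $0$ is a regular value of $g$ and that $(0,0)$ is a regular value of $(f,g)$. On $\{f>0\}$, consider $\phi=g/f$. Then $0$ is a regular value of $\phi$. Choose a regular value $-\Lambda<0$ with $\phi\circ\sigma>-\Lambda$, and set $Q=\{-\Lambda\le\phi\le0\}$.

The closure of $Q$ in $N$ is compact. Since $|g|\le\Lambda f$ on $Q$, the set $\overline Q-Q$ lies in the compact set $B=\{f=g=0\}$. Near $B$, the forms $df$ and $dg$ are independent, so $d\phi=(dg-\phi\,df)/f$ does not vanish. Hence the critical points of $\phi$ in $Q$ form a compact subset of the interior of $Q$. At each of them,
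$$\nabla^2\phi=(\nabla^2g-\phi\nabla^2f)/f,\quad\phi\le0,$$
so $\phi$ is strictly $k$-convex there. After a $C^2$-small perturbation supported near this compact set, $\phi$ has finitely many critical points in $Q$. They are nondegenerate, and the Hessian at each one has at least $n-k+1$ positive eigenvalues.

Near $B$, choose a vector field $\xi$ with $\xi f=0$ and $\xi g=1$. Then $\xi\phi>0$ where $f>0$. Patching $\xi$ with $\nabla\phi$ gives a gradient-like field for $\phi$ that preserves $f$ on $Q\cap\{f\le t\}$ for some $t>0$. Its flow lines in $Q$ therefore cannot escape to $B$, and the deformation arguments of Morse theory \cite[\S3]{Mi} apply to $-\phi$. They show that $\{\phi\ge-\Lambda\}$ is obtained from $\{\phi\ge0\}$, up to homotopy, by attaching cells of dimension at least $n-k+1$. Thus this pair is $(n-k)$-connected, and the lemma follows.
\end{proof}

\begin{prop}\label{prop:axis}
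Assume (\ref{eq:blowup}), where $Y=\R^m\times C(L)$ and $m\le k-1$. Let $A$ be a closed subset of the axis containing $o$, and let $0<a\le1$. Then the following holds for all large $i$.

Let $j\le n-k$, and let $\sigma:D^j\to B_1(p_i)$ be a map with $d(\sigma(\partial D^j),A)\ge a$. Then $\sigma$ is homotopic in $B_5(p_i)$, relative to $\partial D^j$, to a map whose image has distance at least $a/(4n)$ from $A$.
\end{prop}

\begin{proof}
Let $c=a/(4n)$, so that $4c^2<\beta a^2$. Set
$$A_0=A\cap\{|y|\le3\},\quad A_1=A\cap\{|y|\ge3\}.$$
We apply Proposition \ref{prop:separate} twice on $\overline B_5(p_i)$.

First, let $x,z\in Y$ satisfy $d(x,A_0)\ge a$ and $d(z,A_0)\le c$. Put $q=y(x)$ and let $t$ be the distance from $q$ to $y(A_0)$. Then $s(x)^2+t^2\ge a^2$, $s(z)\le c$, and $t\le|y(z)-q|+c$. The last inequality gives $|y(z)-q|^2\ge t^2/2-c^2$. Therefore,
$$F_q(x)-F_q(z)\ge s(x)^2+\beta t^2/2-2c^2\ge\beta a^2/2-2c^2>0.$$
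We obtain a strictly $k$-convex function $g$ on $\overline B_5(p_i)$ that is negative where $d(\cdot,A_0)\le c$ and positive where $d(\cdot,A_0)\ge a$. Its sublevel sets at small positive levels lie in $B_a(A_0)$, so they are compact subsets of $B_5(p_i)$.

Second, we have $F_0\ge-\beta$ on $\overline B_1(o)$, while $F_0\le c^2-4\beta<-\beta$ where $d(\cdot,A_1)\le c$. We obtain a strictly $k$-convex function $f$ on $\overline B_5(p_i)$ that is positive on $\overline B_1(p_i)$ and negative where $d(\cdot,A_1)\le c$.

Lemma \ref{lem:morse} now moves $\sigma$ into $\{f>0,\ g\ge0\}$. All points of this set have distance greater than $c$ from both $A_0$ and $A_1$.
\end{proof}

For the rest of this section, we fix $M_i\ghto X$ and $\eta$ as in Theorem \ref{thm:lefschetz}. The next lemma uses the fact that a set of almost constant density lies near the axis of a cone at all small scales.

\begin{lem}\label{lem:pinched}
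Given $0<a\le1$, there is $\tau>0$ with the following property. Let $E\subseteq\Sing^{k-1}_\eta$ be a compact set on which $\theta$ varies by at most $\tau$. Then the statement below holds for all sufficiently small $r$, and for all $i$ large depending on $r$.

Let $x\in E$ and $j\le n-k$. Every map $\sigma:D^j\to M_i\cap B_{r/2}(x)$ with $d(\sigma(\partial D^j),E)\ge ar$ is homotopic in $M_i\cap B_{6r}(x)$, relative to $\partial D^j$, to a map whose image has distance at least $ar/(10n)$ from $E$.
\end{lem}

\begin{proof}
Suppose that this fails for sets $E_l$ with $\tau_l\to0$. Let $\theta_l$ be the infimum of $\theta$ on $E_l$. The open sets $\{\vartheta(\cdot,t)>\theta_l-\tau_l\}$ increase as $t\downarrow0$ and cover $E_l$. By compactness, there is $0<t_l\le1$ such that
\begin{equation}\label{eq:pinched}
|\vartheta(z,t)-\theta_l|\le\tau_l\quad\text{for all }z\in E_l,\ 0<t\le t_l.
\end{equation}
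We can choose $r_l\le t_l/l$, a point $x_l\in E_l$, and an index $i(l)$ for which the statement fails, with $M_{i(l)}$ at Hausdorff distance less than $r_l/l$ from $X$. Let $p_l\in M_{i(l)}$ be a point nearest to $x_l$.

Rescale all distances by $r_l^{-1}$ and pass to a subsequence. Then $(X,x_l)$ and $(M_{i(l)},p_l)$ converge to the same space $(Y,o)$, condition (\ref{eq:blowup}) holds, and $E_l$ converges to a closed set $A\ni o$. By (\ref{eq:pinched}) and volume convergence, $t^{-n}\mathcal{H}^n(B_t(z))$ is independent of $t$ for each $z\in A$. So every point of $A$ is a vertex of $Y$. Write $Y=\R^m\times C(L)$ with $m$ maximal. By Theorem \ref{pre:cone}(2), $A$ lies on the axis. Moreover $m\le k-1$, since otherwise $B_{r_l}(x_l)$ would be $(k,\eta)$-symmetric for large $l$, contrary to $x_l\in\Sing^{k-1}_\eta$.

Now apply Proposition \ref{prop:axis} with $a/2$ in place of $a$. Because $E_l$ converges to $A$ and $a/(8n)>a/(10n)$, the statement holds for large $l$. This is a contradiction.
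\end{proof}

Let us call a compact set $E\subseteq X$ \emph{avoidable} if, for every $\rho>0$, the conclusion of Theorem \ref{thm:lefschetz} holds with $E$ in place of $\Sing^{k-1}_\eta$.

\begin{lem}\label{lem:avoidable}
There is $\tau>0$ such that every compact set $E\subseteq\Sing^{k-1}_\eta$ on which $\theta$ varies by at most $\tau$ is avoidable.
\end{lem}

\begin{proof}
For $r>0$ and $-1\le j\le n-k$, set
$$r_j=100^{j+1}r,\quad\delta_j=(10n)^{-j-1}r.$$
The ratios $a_j=\delta_{j-1}/r_j$, where $0\le j\le n-k$, do not depend on $r$. Choose $\tau$ so that Lemma \ref{lem:pinched} holds for all of them. Given $E$ and $\rho$, choose $r$ so small that $12r_{n-k}<\rho$ and that, for large $i$, the lemma applies with $a_j$ at scale $r_j$ for every $j$.

Let $\phi:P\to M_i$ be a map, where $\dim P\le n-k$. Subdivide $P$ so that the image of each simplex has diameter less than $r$. By induction on the skeleta, we construct a homotopy $H$ starting at $\phi$ such that for each $j$-simplex $T$:\\
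(1) $H(T\times[0,1])$ has diameter at most $12r_j$;\\
(2) $d(H(T\times\{1\}),E)\ge\delta_j$;\\
(3) $H$ is stationary on $T$ if $d(\phi(T),E)\ge r$.

Suppose that $H$ is defined over $\partial T$. If $d(\phi(T),E)\ge r$, then $H$ is stationary on $\partial T$, and we let it be stationary on $T$. Otherwise, pick $x\in E$ with $d(\phi(T),x)<r$. The set $(T\times\{0\})\cup(\partial T\times[0,1])$ is a $j$-disc. Its image lies in the ball around $x$ of radius $2r+12r_{j-1}<r_j/2$, and the image of its boundary has distance at least $\delta_{j-1}=a_jr_j$ from $E$. The homotopy from Lemma \ref{lem:pinched} extends $H$ over $T\times[0,1]$ with properties (1) and (2).

The resulting homotopy moves points by less than $\rho$ and is stationary where $d(\phi,E)\ge2r$. So we can take $\delta=\delta_{n-k}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lefschetz}]
With $\tau$ from Lemma \ref{lem:avoidable}, let
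$$E_l=\{x\in\Sing^{k-1}_\eta\ |\ \theta(x)\le l\tau\},\quad l=0,1,2,\dots$$
These sets are compact because $\theta$ is lower semicontinuous. The set $E_0$ is empty, and $E_l=\Sing^{k-1}_\eta$ once $l\tau\ge1$. Thus it suffices to show that $E_{l+1}$ is avoidable if $E_l$ is.

Let $\rho>0$. Since $E_l$ is avoidable, we can use the parameter $\rho/2$ to move any given map to distance at least $\delta$ from $E_l$, where we may assume $\delta\le\rho$. On the compact set $E=E_{l+1}-B_{\delta/4}(E_l)$, the density lies in $(l\tau,(l+1)\tau]$. By Lemma \ref{lem:avoidable} with the parameter $\delta/4$, a second homotopy moves the map to distance at least some $\delta'$ from $E$. The new map still has distance at least $3\delta/4$ from $E_l$. Hence its distance from $E_{l+1}$ is at least $\min\{\delta/2,\delta'\}$, a number independent of $i$ and of the map. The concatenated homotopy moves points by less than $\rho$ and is stationary at distance at least $\rho$ from $E_{l+1}$.
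\end{proof}

\section{Stability of $\pi_1$}\label{sec:stab}

To deduce Theorem \ref{thm:formula}, we still need to know that no part of the fundamental group hides near the singularities of codimension $2$. A lower bound on Ricci curvature is enough for this.

\begin{prop}\label{prop:codim2}
Given $n\ge3$ and $\nu>0$, there is $\eta_0>0$ such that the following holds. Let $M$ be a complete $n$-manifold with $\Ric\ge-(n-1)$ and $\vol(B_1(p))\ge\nu$. If $B_r(p)$ is $(n-2,\eta_0)$-symmetric for some $r<\eta_0$, then every loop in $B_{\eta_0r}(p)$ is contractible in $M$.
\end{prop}

\begin{proof}
Suppose that there are counterexamples $B_{r_i}(p_i)\subseteq M_i$ with constants $\eta_i\to0$. Rescale by $(\sqrt{\eta_i}\,r_i)^{-1}$ and pass to a subsequence. Then (\ref{eq:blowup}) holds with $k=n-1$, and by Theorem \ref{pre:cone}(3), $Y$ is the product of $\R^{n-2}$ and a cone over a circle. Moreover, $W_i=B_1(p_i)$ contains a loop that is not contractible in $M_i$.

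Let $A$ be the axis. Since $Y-A$ is a flat manifold, Theorem \ref{pre:CC}(3) shows that the manifolds $M_i$ are uniformly locally contractible near each compact subset of $Y-A$. In particular, by extension over the skeleta of fine triangulations, every map from a finite complex to $Y-A$ is a uniform limit of maps to $M_i$. Let $\gamma$ be the circle $\{y=0,\ s=1/2\}$, and let $\gamma_i$ be loops in $W_i$ that converge uniformly to $\gamma$.

We first claim that, for large $i$, the image $G_i$ of $\pi_1(W_i)$ in $\pi_1(M_i)$ is generated by $\gamma_i$. Apply Proposition \ref{prop:axis} with $j=1$ and $a=1/4$. It shows that every loop in $W_i$ based at $\gamma_i(0)$ is homotopic to a loop $\sigma_i$ in $B_5(p_i)$ at distance at least $1/(16n)$ from $A$. A nearby loop $\sigma$ in $Y$ lies in
$$Q=\{|y|\le6,\ 1/(20n)\le s\le6\}.$$
The group $\pi_1(Q)$ is generated by $\gamma$, so $\sigma\gamma^{-d}$ is contractible in $Q$ for some $d\in\mathbb{Z}$. By Lemma \ref{lem:nearby}, $\sigma_i\gamma_i^{-d}$ is contractible in $M_i$. This proves the claim.

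Thus $G_i$ is a nontrivial cyclic group. Consequently, there are a finite prime field $\mathbb{F}$ and a class $\omega\in H^1(W_i;\mathbb{F})$ such that $W_i$ is $\mathbb{F}$-orientable and $\omega(\gamma_i)\ne0$. Indeed, if $W_i$ is orientable, we use any surjection from $G_i$ onto a group of prime order. If it is not, we use the orientation character, which factors through $G_i$.

Choose smooth maps $\Pi_i=(u_i,s_i):W_i\to\R^{n-2}\times\R$ converging uniformly to $(y,s)$, such that $0$ is a regular value of $u_i$ and $(0,1/2)$ is a regular value of $\Pi_i$. For large $i$, the set $\{u_i=0,\ s_i\le1/2\}$ is a compact surface in $W_i$. It has trivial normal bundle, so it is $\mathbb{F}$-oriented. Its boundary is $\Gamma_i=\Pi_i^{-1}(0,1/2)$. Hence
\begin{equation}\label{eq:bounds}
\omega(\Gamma_i)=0.
\end{equation}

On the other hand, $\Gamma_i$ lies in an $o(1)$-neighborhood of $\gamma$. So each component of $\Gamma_i$ is $o(1)$-close to a loop running along $\gamma_i$. By local contractibility, these two loops are homotopic in $N_i=M_i\cap B_{1/10}(\gamma)$. Therefore $[\Gamma_i]=e[\gamma_i]$ in $H_1(N_i;\mathbb{F})$ for some $e\in\mathbb{F}$.

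To see that $e\ne0$, fix a ray from the vertex of the two-dimensional cone. In its product with $\R^{n-2}$, consider the $(n-1)$-disc
$$T=\{|y|^2+(s-1/2)^2\le1/16\}.$$
Let $h_i:T\to W_i$ be smooth maps converging uniformly to the inclusion. Then $\Pi_i\circ h_i$ converges uniformly to the embedding $(y,s)|_T$, so it has degree $\pm1$ over $(0,1/2)$. In other words, the intersection number of $h_i$ and $\Gamma_i$ is $\pm1$. Since $h_i(\partial T)$ misses $N_i$, intersection with $h_i$ is a linear function on $H_1(N_i;\mathbb{F})$. Hence $e\ne0$, and $\omega(\Gamma_i)=e\,\omega(\gamma_i)\ne0$. This contradicts (\ref{eq:bounds}).
\end{proof}

We can now prove the remaining main theorems.

\begin{proof}[Proof of Theorem \ref{thm:formula}]
By volume comparison, all unit balls in $M_i$ have volume at least some $\nu(n,D,v)>0$. Let $\eta_0$ be the corresponding constant from Proposition \ref{prop:codim2}, and fix $\eta\le\eta_0$. Write $\Sigma=\Sing^{n-3}_\eta$ and $U=X-\Sigma$. The open set $U$ is path connected by Theorem \ref{pre:CC}(2). We fix base points $x\in U$ and $x_i\to x$. For $t>0$, let $U(t)$ and $M_i(t)$ be the sets of points of $X$ and $M_i$ at distance at least $t$ from $\Sigma$.

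\emph{Step 1: transferring null-homotopies.} Each $z\in U$ is the center of an $(n-2,\eta)$-symmetric ball of radius less than $\eta$. If $z_i\in M_i$ converges to $z$, then the same is true of $z_i$, with the same radius, for large $i$. We apply Proposition \ref{prop:codim2} at $z_i$ and Theorem \ref{pre:PW} at $z$. Since $U(t/2)$ is compact, there are $0<\lambda(t)<t/10$ and $i(t)$ such that for all $z\in U(t/2)$ and $i\ge i(t)$:\\
(1) all loops in $X\cap B_{2\lambda(t)}(z)$ are contractible in $U$;\\
(2) all loops in $M_i\cap B_{2\lambda(t)}(z)$ are contractible in $M_i$.\\
We also require that, for $i\ge i(t)$, both $d(x_i,x)$ and the Hausdorff distance between $M_i$ and $X$ are less than $\lambda(t)/1000$. Lemma \ref{lem:nearby} then gives the following for $i,j\ge i(t)$.

\begin{itemize}
\item[$(T_t)$] If a loop $\sigma$ is contractible in $U(t)$ or in $M_j(t)$, then every loop in $X$ that is $\lambda(t)/10$-close to $\sigma$ is contractible in $U$, and every loop in $M_i$ that is $\lambda(t)/10$-close to $\sigma$ is contractible in $M_i$.
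\end{itemize}

\emph{Step 2: the homomorphism.} Since $n-k=2$, Theorem \ref{thm:lefschetz} applies to loops and to discs. Applying it twice, we find $t_1>t_2>0$ and $i_0\ge i(t_2)$ such that for all $i\ge i_0$:
\begin{itemize}
\item[$(P_1)$] every element of $\pi_1(M_i,x_i)$ is represented by a loop in $M_i(2t_1)$;
\item[$(P_2)$] every loop in $M_i(t_1/2)$ that is contractible in $M_i$ is contractible in $M_i(t_2)$.
\end{itemize}
Let $\lambda=\lambda(t_2)$ and fix $i\ge i_0$. Given a based loop $\sigma_i$ in $M_i(t_1/2)$, we take a based loop $\sigma$ in $X$ that is $\lambda/10$-close to it, and set
$$\Phi_i:\pi_1(M_i,x_i)\to\pi_1(U,x),\quad[\sigma_i]\mapsto[\sigma].$$
If $\sigma_i$ and $\sigma_i'$ are homotopic in $M_i$, then $\sigma_i^{-1}\sigma_i'$ is contractible in $M_i(t_2)$ by $(P_2)$. By $(T_{t_2})$, the corresponding loop $\sigma^{-1}\sigma'$ is contractible in $U$. Together with $(P_1)$, this shows that $\Phi_i$ is well-defined. It respects concatenation, so it is a homomorphism.

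\emph{Step 3: surjectivity.} The class of every based loop in $U(t_1)$ is in the image of $\Phi_i$, since there is a nearby loop in $M_i(t_1/2)$. Now let $\sigma$ be any based loop in $U$, and take based loops $\sigma_j$ in $M_j$ that converge uniformly to $\sigma$ as $j\to\infty$. By $(P_1)$, $\sigma_j$ is homotopic to a loop $\sigma_j'$ in $M_j(2t_1)$. The loops $\sigma_j^{-1}\sigma_j'$ stay a definite distance from $\Sigma$. By Theorem \ref{thm:lefschetz}, for large $j$ they are contractible in $M_j(t)$, where $t>0$ does not depend on $j$. For large $j$, $(T_t)$ shows that $\sigma$ is homotopic in $U$ to a loop near $\sigma_j'$, and this loop lies in $U(t_1)$. Hence $\Phi_i$ is surjective.

\emph{Step 4: injectivity.} Represent an element of $\ker\Phi_i$ by a loop $\sigma_i$ in $M_i(2t_1)$. Let $\sigma$ be a based loop in $X$ that is $\lambda/100$-close to $\sigma_i$. Then $\sigma$ lies in $U(t_1)$ and is contractible in $U$, hence in $U(t)$ for some $t>0$. This $t$ may be too small for $(T_t)$ to apply to $M_i$, so we pass through a later term of the sequence. Take loops $\sigma_j$ in $M_j$ that converge uniformly to $\sigma$. For large $j$, the loop $\sigma_j$ lies in $M_j(t_1/2)$, is $\lambda/10$-close to $\sigma_i$, and is contractible in $M_j$ by $(T_t)$. By $(P_2)$, it is contractible in $M_j(t_2)$. Now $(T_{t_2})$ shows that $\sigma_i$ is contractible in $M_i$.

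Thus $\Phi_i$ is an isomorphism for every $i\ge i_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
If the theorem fails, then there are manifolds $M_i$ and $N_i$ satisfying its curvature, diameter and volume bounds, with $d_{GH}(M_i,N_i)\to0$ and $\pi_1(M_i)\not\simeq\pi_1(N_i)$. By Gromov's precompactness theorem, we may assume that both sequences converge to the same space $X$. By Theorem \ref{thm:formula}, both groups are isomorphic to $\pi_1(X-\Sing^{n-3}_{\eta_0})$ for large $i$, a contradiction.
\end{proof}

\end{document}
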